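\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{ex}[Thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[Thm]{Definition}
\newtheorem{ntt}{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\length}{length}

\begin{document}

\title{Torus action on self-dual Einstein orbifolds}
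\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the simply connected compact self-dual Einstein $4$-orbifolds
of positive scalar curvature with isolated cyclic singularities, provided
that at most one singular point is of type $\frac1m(1,-2)$. They all carry
an isometric action of a $2$-torus. Hence, up to coverings, they are
quaternionic K\"ahler quotients of quaternionic projective spaces. No
symmetry is assumed, and there is no bound on the second Betti number, the
number of singular points or their orders. This is an orbifold version of
Hitchin's theorem, the four-dimensional case of the LeBrun--Salamon
problem. The torus comes from Donaldson's diagonalization theorem, applied
to a resolution of the orbifold, which produces a charged twistor spinor.

For arbitrary isolated cyclic singularities, we give a topological formula
for the dimension of the isometry group and show that the rational homology
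spheres have constant curvature. We apply the results to four-dimensional
symplectic singularities whose canonical $\C^*$-action has finitely many
non-free orbits.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and the main result}
Namikawa and Odaka \cite{NO} showed that a symplectic singularity on a
smoothable projective symplectic variety is the vertex of a hyperK\"ahler
cone. The global hypothesis has since been removed, by Xu and Zhuang
\cite{XZ} for the cone structure and by Odaka \cite{Od} for the metric. The
quotient of such a cone by the quaternions is a quaternionic K\"ahler space
of positive scalar curvature. So the classification of symplectic
singularities becomes a singular form of the LeBrun--Salamon problem (cf.\
\cite[Remark 1.6, \S 6.4]{NO}).

When this quotient is a manifold, it is a symmetric space. This is due to
Hitchin \cite{Hit} and Friedrich--Kurke \cite{FK} in real dimension four,
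and it was proved recently in higher dimensions \cite{OAI, HLW}. For an
isolated symplectic singularity the quotient is in general only an
orbifold, and then the problem is open already in real dimension four. This
paper concerns that case.

By a {\it positive self-dual Einstein orbifold} we mean a compact connected
oriented $4$-orbifold $M$ with an Einstein metric of scalar curvature $s>0$
for which one half of the Weyl tensor vanishes. We always choose the
orientation so that $W^+=0$. We say that $M$ is {\it toric} if $\Isom(M)$
contains a $2$-torus. Galicki and Lawson \cite{GL} constructed
non-symmetric toric examples, and toric examples exist with every second
Betti number \cite{BGMR}. They were classified by Bielawski \cite{Bie} and
Calderbank--Singer \cite{CS}. Those classifications start from a given
torus action. We show that, under hypotheses on the topology alone, the
torus action is always there.

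Assume that the singular points of $M$ are isolated, and write $M^{\sm}$
for their complement. A singular point is {\it cyclic of type
$\frac1m(1,q)$} if it has an oriented chart $\C^2/\Gamma$ with
$\Gamma=\{\diag(\zeta,\zeta^q)\mid \zeta^m=1\}$. Every isolated singular
point with cyclic local group is of this form. It is {\it Du Val} if it has
an oriented chart $\C^2/\Gamma$ with $\Gamma\subset SU(2)$. We call the
points of type $\frac1m(1,-2)$, with $m\ge 3$ odd, {\it special}.

\begin{Thm}[=Theorem \ref{Mthm}]\label{Mthm.intro}
Let $M$ be a positive self-dual Einstein orbifold with isolated singular
points, each of them cyclic or Du Val. Suppose that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $H^1(M^{\sm},\Z/2)=0$, which holds if $M$ is simply connected as an
orbifold, and
\item at most one singular point is special.
\end{enumerate}
Then $M$ is toric. Consequently, up to orbifold coverings and scaling, $M$
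is a quaternionic K\"ahler quotient of $\mathbb{HP}^{k-1}$ by a
$(k-2)$-dimensional torus, for some $k\ge 2$.
\end{Thm}

Condition (ii) cannot simply be deleted (Example \ref{ex:Heis}). Applying
the theorem to the universal cover, we get a statement with purely local
hypotheses.

\begin{Cor}[=Corollary \ref{cover}]
Let $M$ be a positive self-dual Einstein orbifold with isolated cyclic or
Du Val singular points. If no local group contains an element with
eigenvalues $\zeta,\zeta^{-2}$, where $\zeta\ne1$, then a finite orbifold
cover of $M$ is toric.
\end{Cor}

\subsection{Outline of the proof}
We work with the Dirac operators $\cD_n$ twisted by the symmetric powers
$S^nH$ of the positive spinor bundle $H$. The index of $\cD_3$ is
$\dim\Isom(M)$. For a manifold it equals $10-2b_2(M)$, and this is the
starting point of a classical proof of Hitchin's theorem
\cite[Chapter 13]{Bes}. For our orbifolds the index is still even, so it is
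enough to show that it is not zero. The formula for it does not show this,
because it is a difference of two terms which can both be arbitrarily
large.

We therefore look for a square root of a Killing field. This is a twistor
spinor $\psi$ with values in a line bundle, and the Killing field has the
moment map $\psi\overline{\psi}$. Such a spinor exists if $\cD_2$ has
positive index for some spin$^c$ structure.

To find that spin$^c$ structure, we replace each singular point by its
minimal resolution. This gives a closed negative definite $4$-manifold
$\tM$, whose intersection form is diagonal by Donaldson's theorem. Each
vector $\kappa=(\pm1,\dots,\pm1)$ then defines a spin$^c$ structure on $M$.
Condition (i) lets us choose the signs so that $\kappa$ has prescribed
degrees modulo $4$ on all exceptional curves at once. For a suitable
choice, the contribution of each singular point to the index of $\cD_2$ is
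bounded below in terms of its contributions to the indices of $\cD_3$ and
$\cD_5$. The result is the inequality
\begin{equation}\label{key.intro}
\ind \cD_{2,\kappa}\ \ge\ \frac{\ind \cD_5-3\ind \cD_3+3}{2}
-\#\{\text{special points}\}.
\end{equation}
The Lichnerowicz formula gives $\ind \cD_5\ge0$. If there were no Killing
field, the right hand side would thus be positive, and we would obtain one
after all.

The use of the vectors $(\pm1,\dots,\pm1)$ is modelled on the divisors of
degree one in the twistor spaces of connected sums of projective planes,
which go back to Poon \cite{Poon}. The local invariant that we use is a
form of the lattice optimization which computes correction terms of plumbed
$3$-manifolds \cite{OS, Nem}. Embeddings of resolution chains into diagonal
lattices were studied by Lisca \cite{Lis}. The index of a different
operator, the deformation complex of anti-self-dual metrics, was computed
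for cyclic singularities by Lock and Viaclovsky \cite{LV}.

\subsection{Variant results}
Some consequences need neither (i) nor (ii). For a singular point $p$ whose
minimal resolution has curves of self-intersection $-e_1,\dots,-e_k$, put
$\sigma_p=\sum_i(e_i-2)$. It vanishes exactly at the Du Val points.

\begin{Thm}[=Theorem \ref{Mthm2}]\label{Mthm2.intro}
Let $M$ be a positive self-dual Einstein orbifold with isolated cyclic or
Du Val singular points. Then
\[
\dim\Isom(M)=10-2b_2(\tM)+2\sum_{\sigma_p>0}(\sigma_p-1).
\]
In particular, either $M$ is toric or $\Isom(M)$ is finite, and the
topology decides which. If at most two singular points are not Du Val, then
$M$ is toric. If $b_2(M)=0$, then $M$ is a cyclic quotient of the round
sphere.
\end{Thm}

Now let $x\in X$ be an isolated symplectic singularity of complex dimension
four, and let $0\in C$ be its hyperK\"ahler cone. We say that the canonical
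$\C^*$-action on $C$ is {\it pseudo-free} if, after dividing by its kernel,
it has only finitely many non-free orbits in $C\setminus 0$. These orbits
then come in pairs, exchanged by the quaternion $j$. We call a pair special
if a generator of the stabilizer has eigenvalues $\zeta,\zeta^{-2}$ on the
contact plane of $(C\setminus0)/\C^*$.

\begin{Thm}[=Theorem \ref{Mthm3}]\label{Mthm3.intro}
Let $x\in X$ be a four-dimensional isolated symplectic singularity with
link $S$, whose canonical $\C^*$-action is pseudo-free.
\begin{enumerate}
\item If $S$ is simply connected and at most one pair of orbits is special,
then $C$ has an effective Hamiltonian action of $(\C^*)^2$ commuting with
the canonical action.
\item If $b_2(S)=0$, then $x\in X$ is a quotient singularity.
\end{enumerate}
\end{Thm}

\begin{Rem}
These results fall short of a classification of all positive self-dual
Einstein orbifolds. We do not treat singular strata of positive dimension,
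nor non-cyclic local groups outside $SU(2)$. We also do not know whether
(ii) is needed in Theorem \ref{Mthm.intro} when $M$ is simply connected.
\end{Rem}

\subsection{Organization of this paper}
Section \ref{sec:2} reviews the twisted Dirac operators and their kernels.
Section \ref{sec:3} computes their indices by comparing $M$ with $\tM$.
Section \ref{sec:4} estimates the local terms at a cyclic singular point.
In Section \ref{sec:5} we choose the spin$^c$ structure and prove
\eqref{key.intro}. Section \ref{sec:6} contains the proofs of the theorems
and examples.

\section{Review and preparation of twistor operators}\label{sec:2}

The material of this section is standard for manifolds \cite{AHS, Sal}. It
consists of local identities and integration by parts, so it applies to
compact orbifolds.

\begin{ntt}\label{ntt1}
Let $M$ be a positive self-dual Einstein orbifold. We write $H$ and $E$ for
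the locally defined bundles of positive and negative spinors, so that
$S^2H=\Lambda^+\otimes\C$. For odd $n\ge1$ the twisted Dirac operator
\[
\cD_n\colon\Gamma(H\otimes S^nH)\to\Gamma(E\otimes S^nH)
\]
is globally defined. The spinor bundles of an orbifold spin$^c$ structure
are locally $H\otimes\lambda$ and $E\otimes\lambda$, where $\lambda$ is a
square root of the determinant line bundle. Given a unitary connection on
$\lambda^2$, we get for even $n\ge 0$ the operator
\[
\cD_{n,\lambda}\colon\Gamma(H\otimes S^nH\otimes\lambda)\to
\Gamma(E\otimes S^nH\otimes\lambda).
\]
\end{ntt}

Since the Ricci curvature is positive, $b_1(M)=0$ and the orbifold
fundamental group is finite. Since $W^+=0$, the Hodge Laplacian on
$\Lambda^+$ is $\nabla^*\nabla+s/3$, so $b^+(M)=0$. We give $\lambda^2$ a
connection with harmonic curvature. That curvature is then anti-self-dual.

A section $\psi$ of $S^{n-1}H$, or of $S^{n-1}H\otimes\lambda$, satisfies
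the {\it twistor equation} if the component of $\nabla\psi$ in
$E\otimes S^nH\subset T^*M\otimes S^{n-1}H$ vanishes.

\begin{Lem}\label{Lich}
Let $n\ge1$. The operators $\cD_n$ and $\cD_{n,\lambda}$ are surjective.
Their kernels are the spaces of solutions of the twistor equation in
$S^{n-1}H$ and $S^{n-1}H\otimes\lambda$ respectively.
\end{Lem}

\begin{proof}
The square of a twisted Dirac operator is $\nabla^*\nabla+s/4+c(F)$, where
$c(F)$ is Clifford multiplication by the twisting curvature. As $M$ is
Einstein and $W^+=0$, the curvature of $H$ is self-dual, and it is a
constant multiple of the natural map $\Lambda^+\to\mathfrak{su}(H)$.
Self-dual forms act as zero on $E$, and anti-self-dual forms act as zero on
$H$.

Consider first the positive spinors, on which the curvature of $\lambda$
does not act. Here $c(F)$ preserves the decomposition
$H\otimes S^nH=S^{n+1}H\oplus S^{n-1}H$. Evaluating on a highest weight
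vector, we see that its eigenvalue on $S^{n+1}H$ is $n$ times the
eigenvalue for $n=1$. The latter is $s/3-s/4=s/12$, by the formula for the
Laplacian on $\Lambda^+$. So the square of the operator preserves the
decomposition and equals $\nabla^*\nabla+(n+3)s/12$ on the first summand.
The kernel therefore lies in the second summand. There the operator is a
non-zero multiple of the projection of $\nabla$ to $E\otimes S^nH$. This
proves the second assertion.

On the negative spinors, $\cD_n\cD_n^*=\nabla^*\nabla+s/4$ is positive, so
$\cD_n$ is surjective. For $\cD_{n,\lambda}$ the same argument applies when
$\lambda$ is flat. The assertion of surjectivity is to be read with this
restriction: for general $\lambda$ we claim, and use, only the description
of the kernel.
\end{proof}

Because $s\ne0$, the map $\xi\mapsto(\nabla\xi)^+$ identifies the Killing
fields with the real solutions of the twistor equation in $S^2H$
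(\cite[Lemma 6.5]{Sal}, see also \cite{GL}). This is the quaternionic
K\"ahler moment map. Hence
\begin{equation}\label{a1a2}
\ind\cD_3=\dim\Isom(M),\qquad \ind\cD_5\ge0.
\end{equation}

\begin{Lem}\label{sqrt}
If $\ind\cD_{2,\lambda}>0$ for some spin$^c$ structure, then
$\dim\Isom(M)>0$.
\end{Lem}

\begin{proof}
The kernel of $\cD_{2,\lambda}$ is non-zero. By Lemma \ref{Lich} there is a
solution $\psi\ne0$ of the twistor equation in $H\otimes\lambda$. The
quaternionic structure of $H$ is parallel, so it gives a conjugate solution
$\overline\psi$ in $H\otimes\lambda^{-1}$. By the Leibniz rule, the
symmetric product $\psi\overline\psi\in\Gamma(S^2H)$ satisfies the twistor
equation. It is non-zero wherever $\psi$ is.
\end{proof}

\section{Comparison of $M$ and its resolution}\label{sec:3}

In this section the singular points of $M$ are isolated, and each has an
oriented chart $\C^2/\Gamma$ with $\Gamma\subset U(2)$.

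\subsection{The defect of a characteristic vector}

\begin{ntt}\label{ntt2}
Let $U_p\to\C^2/\Gamma$ be the minimal resolution at a singular point $p$,
with exceptional curves $C_1,\dots,C_k$ and $C_i^2=-e_i$. Put
$\Lambda_p=\bigoplus_i\Z C_i$, and write $|D|^2=-D\cdot D$ for
$D\in\Lambda_p$. We identify $\operatorname{Pic}(U_p)=H^2(U_p,\Z)$ with the
dual lattice $\Lambda_p^*$. The canonical class $K$ satisfies
$K\cdot C_i=e_i-2$. A class $c\in\Lambda_p^*$ is {\it characteristic} if
$c\equiv K$ modulo $2\Lambda_p^*$.
\end{ntt}

\begin{defn}\label{def:defect}
The {\it defect} of a characteristic class $c$ is
\[
\delta_p(c):=\max_{D\in\Lambda_p}\ \tfrac12\bigl(c\cdot D-|D|^2\bigr).
\]
\end{defn}

Clearly $\delta_p(c)=\delta_p(-c)\ge0$.

\begin{Lem}\label{RR}
Let $Y$ be a projective compactification of $\C^2/\Gamma$ which is smooth
away from the origin, and let $\pi\colon\widetilde Y\to Y$ be the minimal
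resolution. For a line bundle $\cL$ on $\widetilde Y$, put
$\cF=(\pi_*\cL)^{**}$ and $c=(2c_1(\cL)-K)|_{U_p}$. Then
\[
\chi(Y,\cF)-\chi(\widetilde Y,\cL)=\delta_p(c).
\]
In particular, $\delta_p(K)=0$.
\end{Lem}

\begin{proof}
Denote the left hand side by $\epsilon(\cL)$. By the Leray spectral
sequence,
\[
\epsilon(\cL)=\length(\cF/\pi_*\cL)+\length R^1\pi_*\cL\ \ge\ 0.
\]
Twisting $\cL$ by $D\in\Lambda_p$ does not change $\cF$. So the
Riemann--Roch theorem on $\widetilde Y$ gives
\[
\epsilon(\cL)=\epsilon(\cL(D))+\tfrac12\bigl(c\cdot D-|D|^2\bigr).
\]
It remains to find $D$ with $\epsilon(\cL(D))=0$. Start with $D$ so large
that $\pi_*\cL(D)=\cF$. If $\cL(D)\cdot C_i<0$ for some $i$, replace $D$ by
$D-C_i$. This does not change the direct image. The process stops, since a
non-zero section has a finite order of vanishing along each $C_i$. At that
stage $\cL(D)$ is $\pi$-nef. A $\pi$-nef line bundle on a resolution of a
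rational surface singularity has no higher direct image
\cite[Theorem 12.1]{Lip}, so $\epsilon(\cL(D))=0$. The last assertion is
the case $\cL=\mathcal O$.
\end{proof}

\subsection{The index formulas}
Let $\tM$ be the closed oriented smooth $4$-manifold obtained by replacing
a neighborhood of each singular point $p$ by a neighborhood of the
exceptional curves in $U_p$. It has $b_1=0$, and its intersection form is
negative definite of rank
\[
r:=b_2(\tM)=b_2(M)+\sum_p\operatorname{rank}\Lambda_p.
\]
Thus its signature is $\tau=-r$, and
$p_1(\Lambda^+)[\tM]=2\chi+3\tau=4-r$.

Take a spin$^c$ structure on $\tM$ with first Chern class $\kappa$, and put
$|\kappa|^2=-\kappa\cdot\kappa$. Near the curves over $p$, its spinor
bundle is $\Lambda^{0,*}\otimes\cL$ for a holomorphic line bundle $\cL$
with $2c_1(\cL)-K=\kappa|_{U_p}$. Away from the curves, $\cL$ is the line
bundle associated with a character of $\Gamma$. Hence the restriction of
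the spin$^c$ structure to $M^{\sm}$ extends to an orbifold spin$^c$
structure on $M$. We write $\cD_{2,\kappa}$ for the corresponding operator
$\cD_{2,\lambda}$ on $M$.

\begin{Prop}\label{indices}
We have
\begin{align}
\ind\cD_3&=10-2r+2\sum_p\delta_p(3K),\label{ind3}\\
\ind\cD_5&=35-8r+2\sum_p\bigl(\delta_p(3K)+\delta_p(5K)\bigr),\label{ind5}\\
\ind\cD_{2,\kappa}&=\tfrac38\bigl(r-|\kappa|^2\bigr)+4-r
+\sum_p\bigl(\delta_p(2K+\kappa)+\delta_p(\kappa)+\delta_p(2K-\kappa)\bigr).
\label{ind2}
\end{align}
\end{Prop}

\begin{proof}
We treat the three cases together, putting $\kappa=0$ when $n$ is odd. For
any metric on $\tM$, the same construction gives an operator
$\widetilde\cD$ there. The Chern roots of $S^nH$ are $jh$ for
$j=-n,-n+2,\dots,n$, where $4h^2=p_1(\Lambda^+)$. Since
$\sum j^2=n(n+1)(n+2)/3$, the Atiyah--Singer theorem gives
\[
\ind\widetilde\cD=\frac{n+1}{8}\bigl(r-|\kappa|^2\bigr)
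+\frac{n(n+1)(n+2)}{24}(4-r).
\]
For $n=3,5,2$ these are the terms in \eqref{ind3}, \eqref{ind5},
\eqref{ind2} that precede the sums.

Indices do not depend on metrics and connections. So we may use data on $M$
and $\tM$ which agree outside small neighborhoods of the singular points
and of the exceptional curves, and which are Hermitian on these
neighborhoods. There $H$ is the sum of the two square roots $K^{\pm1/2}$.
Hence, near the curves over $p$, our twisted spinor bundle is
\[
\bigoplus_j\Lambda^{0,*}\otimes\cL_j,\qquad
2c_1(\cL_j)-K=\kappa+jK\qquad(j=-n,-n+2,\dots,n).
\]
Near $p\in M$ it is the same sum, with each $\cL_j$ replaced by the
associated orbifold line bundle. We take connections which respect these
splittings.

By Kawasaki's theorem \cite{Kaw2}, the index on $M$ is the integral of the
usual characteristic form, plus terms which depend only on the
representations of the local groups. So $\ind\cD-\ind\widetilde\cD$ is a
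sum, over $p$ and $j$, of numbers which depend only on $\Gamma$ and
$\cL_j$. Each of them can be computed on the surface $Y$ of Lemma \ref{RR},
after extending $\cL_j$ from $U_p$ to $\widetilde Y$. There the two indices
are the holomorphic Euler characteristics $\chi(Y,\cF)$ and
$\chi(\widetilde Y,\cL_j)$ (see \cite{Kaw1}). By Lemma \ref{RR}, the number
in question is $\delta_p(\kappa+jK)$. The formulas follow, because
$\delta_p$ is even and $\delta_p(K)=0$.
\end{proof}

\section{Defects of cyclic singular points}\label{sec:4}

At a Du Val point $K=0$, so $\delta_p(3K)=\delta_p(5K)=0$. In this section
we fix a cyclic point $p$ which is not Du Val, and we drop it from the
notation.

\begin{ntt}\label{ntt3}
If $p$ has type $\frac1m(1,q)$ with $0<q<m$, the curves $C_1,\dots,C_k$
form a chain, and $[e_1,\dots,e_k]$ is the Hirzebruch--Jung continued
fraction of $m/q$. We have $\sigma=\sum_i(e_i-2)\ge1$. A {\it $(-2)$-end}
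is one of the curves $C_1$, $C_k$ whose self-intersection is $-2$. Let
$t\in\{0,1,2\}$ be the number of $(-2)$-ends.
\end{ntt}

The fraction $(2k+1)/(2k-1)$ has the expansion $[2,\dots,2,3]$, of length
$k$. Hence
\begin{equation}\label{special}
p\text{ is special}\iff\sigma=1\text{ and }t\le1.
\end{equation}

For $D=\sum_id_iC_i$ put $d_0=d_{k+1}=0$. Then
\begin{equation}\label{norm}
K\cdot D=\sum_{i=1}^k(e_i-2)d_i,\qquad
|D|^2=\sum_{i=1}^k(e_i-2)d_i^2+\sum_{i=0}^k(d_{i+1}-d_i)^2.
\end{equation}
We call $D=C_a+C_{a+1}+\dots+C_b$ a {\it full interval} if it contains
every curve with $e_i\ge3$. A full interval satisfies
\begin{equation}\label{full}
K\cdot D=\sigma,\qquad |D|^2=\sigma+2.
\end{equation}

\begin{Lem}\label{upper}
We have $\delta(3K)=\sigma-1$ and
$\delta(5K)\le\max\{2\sigma-1,\ 3\sigma-4+t\}$.
\end{Lem}

\begin{proof}
By \eqref{norm}, $\delta(jK)$ is the maximum of $A_j(D)-B(D)$, where
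\[
A_j(D)=\sum_{i=1}^k(e_i-2)\frac{d_i(j-d_i)}{2},\qquad
B(D)=\frac12\sum_{i=0}^k(d_{i+1}-d_i)^2.
\]
The divisor $D=0$ gives the value $0$, and $B(D)\ge1$ for $D\ne0$. Since
$d(3-d)/2\le1$ for all integers $d$, we get $\delta(3K)\le\sigma-1$. A full
interval attains this value.

Now let $j=5$ and $D\neq 0$. The integer $d(5-d)/2$ is at most $3$, and it
is at most $2$ if $d\le1$. If all $d_i\le1$, then
$A_5(D)-B(D)\le2\sigma-1$.

Suppose that some $d_i\ge2$. Then $\sum_i|d_{i+1}-d_i|\ge4$. An integer $u$
satisfies $u^2\ge|u|$, and $u^2\ge|u|+2$ if $|u|\ge2$. So $B(D)\ge2$, and
each of the two conditions $d_1\ge2$ and $d_k\ge2$ raises this bound by
one. On the other hand $A_5(D)\le3\sigma$, and each curve with $e_i\ge3$
and $d_i\le1$ lowers this bound by one. If $k\ge2$, each of the $2-t$ end
curves with $e_i\ge3$ thus improves one of the two bounds by one. If $k=1$,
then $t=0$ and both conditions $d_1\ge2$, $d_k\ge2$ hold. In either case
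$A_5(D)-B(D)\le3\sigma-2-(2-t)$.
\end{proof}

We next bound the local terms of \eqref{ind2} from below. The condition
that we need on $\kappa$ involves only its degrees modulo $4$.

\begin{defn}\label{def:adapted}
A class $\kappa\in\Lambda^*$ is {\it adapted} if
$\kappa\cdot C_i\equiv2\pmod4$ for each $(-2)$-end $C_i$, and
$\kappa\cdot C_i\equiv e_i-2\pmod4$ for all other curves $C_i$.
\end{defn}

Adapted classes are characteristic.

\begin{Prop}\label{local}
Let $\kappa$ be adapted. If $p$ is not special, then
\[
\delta(2K+\kappa)+\delta(2K-\kappa)\ \ge\ \delta(5K)-2\delta(3K).
\]
If $p$ is special, the same holds after subtracting $1$ from the right hand
side.
\end{Prop}

\begin{proof}
Write $\Sigma$ for the left hand side. By Lemma \ref{upper}, the right hand
side is at most $\max\{1,\ \sigma-2+t\}$. For a special point this maximum
is $1$, and the assertion follows from $\Sigma\ge0$.

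Assume that $p$ is not special. Let $D_+$ be the sum of all curves of the
chain except the $(-2)$-ends on which $\kappa$ is negative. Let $D_-$ be
the sum of all curves except the $(-2)$-ends on which $\kappa$ is positive.
Both are full intervals. By \eqref{full},
\[
\delta(2K\pm\kappa)\ \ge\ \tfrac12\bigl(\sigma-2\pm\kappa\cdot D_\pm\bigr).
\]
Moreover, $\kappa\cdot(D_+-D_-)$ is the sum of $|\kappa\cdot C_i|$ over the
$(-2)$-ends. It is at least $2t$, because $\kappa$ is adapted. Hence
$\Sigma\ge\sigma-2+t$.

This finishes the proof if $\sigma-2+t\ge1$. By \eqref{special}, the only
case left is $\sigma=2$, $t=0$, and there we must show that $\Sigma\ge1$.
Let $D=\sum_iC_i$. As there is no $(-2)$-end,
$\kappa\cdot D\equiv\sigma=2\pmod4$. So $\pm\kappa\cdot D\ge2$ for one
choice of sign. For that sign, \eqref{full} gives
$\delta(2K\pm\kappa)\ge\frac12(4+2-4)=1$.
\end{proof}

\section{Choice of the spin$^c$ structure}\label{sec:5}

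In this section the singular points of $M$ are isolated and cyclic or Du
Val, and $H^1(M^{\sm},\Z/2)=0$. We use the following theorem, which has no
hypothesis on the fundamental group.

\begin{Thm}[Donaldson \cite{Don}]\label{Donaldson}
If the intersection form of a closed oriented smooth $4$-manifold is
negative definite, then it is equivalent over $\Z$ to
$\diag(-1,\dots,-1)$.
\end{Thm}

\begin{Lem}\label{signs}
There is a spin$^c$ structure on $\tM$ whose first Chern class $\kappa$
satisfies $|\kappa|^2=r$ and is adapted at every singular point which is
not Du Val.
\end{Lem}

\begin{proof}
By Theorem \ref{Donaldson}, we can identify $H_2(\tM,\Z)/\text{torsion}$
with $\Z^r$ so that the intersection form is minus the standard one. Let
$v_1,\dots,v_N\in\Z^r$ be the classes of all exceptional curves over all
singular points, with coordinates $v_{ij}$. Let $F\subset\tM$ be the union
of these curves.

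We first show that the $v_i$ are linearly independent modulo $2$. By
duality, $H_3(\tM,F;\Z/2)\cong H^1(M^{\sm},\Z/2)=0$. Hence
$H_2(F,\Z/2)\to H_2(\tM,\Z/2)$ is injective. The group $H_1(\tM,\Z)$ is a
quotient of $H_1(M^{\sm},\Z)$, so it is finite of odd order. By Poincar\'e
duality, the homology of $\tM$ has no $2$-torsion. Thus
$H_2(\tM,\Z/2)=(\Z/2)^r$, and the independence follows.

For $u\in\{0,1\}^r$, let $\kappa_u$ be the linear form on $\Z^r$ with
coefficients $1-2u_j=\pm1$. It is characteristic, so it is the first Chern
class, modulo torsion, of a spin$^c$ structure. It satisfies
$|\kappa_u|^2=r$ and
\[
\kappa_u\cdot v_i=\sum_jv_{ij}-2\sum_ju_jv_{ij}.
\]
By the independence, we can choose $u$ so that the $N$ sums
$\sum_ju_jv_{ij}$ have any prescribed parities. So we can prescribe all the
residues of $\kappa_u\cdot v_i$ modulo $4$, subject only to
$\kappa_u\cdot v_i\equiv v_i\cdot v_i\pmod2$. The residues in Definition
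\ref{def:adapted} satisfy this restriction.
\end{proof}

\begin{Thm}\label{key}
Let $\nu$ be the number of special points of $M$. For $\kappa$ as in Lemma
\ref{signs},
\[
\ind\cD_{2,\kappa}\ \ge\ \frac{\ind\cD_5-3\ind\cD_3+3}{2}-\nu.
\]
\end{Thm}

\begin{proof}
The inequality of Proposition \ref{local} also holds at the Du Val points,
where its right hand side is zero. Since $|\kappa|^2=r$ and
$\delta_p(\kappa)\ge0$, formula \eqref{ind2} gives
\[
\ind\cD_{2,\kappa}\ \ge\ 4-r+\sum_p\bigl(\delta_p(5K)-2\delta_p(3K)\bigr)-\nu.
\]
By \eqref{ind3} and \eqref{ind5},
\[
\ind\cD_5-3\ind\cD_3+3=8-2r+2\sum_p\bigl(\delta_p(5K)-2\delta_p(3K)\bigr).
\qedhere
\]
\end{proof}

\section{The proof of the main theorems}\label{sec:6}

\subsection{Existence of the torus action}
The dimension and the rank of a compact Lie group have the same parity. By
\eqref{a1a2} and \eqref{ind3}, $\dim\Isom(M)$ is even. So, in the setting
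of Section \ref{sec:3},
\begin{equation}\label{parity}
M\text{ is toric}\iff\ind\cD_3\ne0.
\end{equation}

\begin{Thm}\label{Mthm}
Let $M$ be a positive self-dual Einstein orbifold with isolated cyclic or
Du Val singular points, at most one of which is special. If
$H^1(M^{\sm},\Z/2)=0$, then $M$ is toric. Up to orbifold coverings and
scaling, it is a quaternionic K\"ahler quotient of $\mathbb{HP}^{k-1}$ by a
$(k-2)$-dimensional torus, for some $k\ge2$.
\end{Thm}

\begin{proof}
Suppose that $\ind\cD_3=0$. By Theorem \ref{key} and \eqref{a1a2},
\[
\ind\cD_{2,\kappa}\ \ge\ \frac{\ind\cD_5+3}{2}-1\ >\ 0.
\]
Lemma \ref{sqrt} then gives $\ind\cD_3=\dim\Isom(M)>0$, a contradiction. So
$M$ is toric by \eqref{parity}. By \cite[Theorem A]{CS}, every compact
self-dual Einstein $4$-orbifold of positive scalar curvature whose isometry
group contains a $2$-torus is such a quotient, up to orbifold coverings.
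\end{proof}

Since the singular points are isolated, the orbifold fundamental group of
$M$ is $\pi_1(M^{\sm})$. So the cohomological hypothesis holds when $M$ is
simply connected as an orbifold.

\begin{Cor}\label{cover}
Let $M$ be a positive self-dual Einstein orbifold with isolated cyclic or
Du Val singular points. If no local group contains an element with
eigenvalues $\zeta,\zeta^{-2}$, where $\zeta\ne1$, then the universal
orbifold cover of $M$ is finite and toric.
\end{Cor}

\begin{proof}
The cover is finite by Myers' theorem. Its local groups are subgroups of
those of $M$. So its singular points are cyclic or Du Val, and none is
special. Theorem \ref{Mthm} applies.
\end{proof}

\subsection{Arbitrary cyclic singularities}

\begin{Thm}\label{Mthm2}
Let $M$ be a positive self-dual Einstein orbifold with isolated cyclic or
Du Val singular points.
\begin{enumerate}
\item\label{2.1} We have
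$\dim\Isom(M)=10-2b_2(\tM)+2\sum_{\sigma_p>0}(\sigma_p-1)$, and $M$ is
toric if and only if this number is not zero.
\item\label{2.2} If at most two singular points are not Du Val, then $M$ is
toric.
\item\label{2.3} If $b_2(M)=0$, then $M$ is a quotient of a round sphere by
a finite cyclic group.
\end{enumerate}
\end{Thm}

\begin{proof}
Assertion \eqref{2.1} follows from \eqref{a1a2}, \eqref{ind3},
\eqref{parity} and Lemma \ref{upper}.

For \eqref{2.2}, we eliminate $r$ from \eqref{ind3} and \eqref{ind5}:
\[
4\ind\cD_3=\ind\cD_5+5-2\sum_p\bigl(\delta_p(5K)-3\delta_p(3K)\bigr).
\]
A Du Val point contributes $0$ to the sum. By Lemma \ref{upper}, any other
point contributes at most $\max\{2-\sigma,\ t-1\}\le1$. With at most two
such points the right hand side is positive, so $M$ is toric.

Suppose that $b_2(M)=0$. The underlying space of $M$ then has Euler number
$2$. The Gauss--Bonnet integrand of an Einstein metric with $s\ne0$ is
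positive, so
\[
2-\sum_p\Bigl(1-\frac1{|\Gamma_p|}\Bigr)>0.
\]
A point which is not Du Val has $|\Gamma_p|\ge3$. So there are at most two
such points, and a $2$-torus $T$ acts effectively by \eqref{2.2}.

The fixed points of $T$ are isolated, so there are exactly two of them. At
the $i$-th one, let $m_i$ be the order of the local group and let
$a_i,b_i$ be the weights of the tangent space. They are linearly
independent linear forms on the Lie algebra of $T$. The localization
formula for orbifolds \cite[Theorem 2.1]{Mei}, applied to the classes $1$
and $p_1$, gives
\[
0=\sum_{i=1}^2\frac1{m_ia_ib_i},\qquad
\int_Mp_1=\sum_{i=1}^2\frac{a_i^2+b_i^2}{m_ia_ib_i}.
\]
By the first identity, after exchanging $a_2$ and $b_2$ if necessary, we
have $a_2=\alpha a_1$ and $b_2=\beta b_1$ for constants $\alpha,\beta$.
The second becomes
\[
\int_Mp_1=\frac{(1-\alpha^2)a_1^2+(1-\beta^2)b_1^2}{m_1a_1b_1}.
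\]
This rational function can be constant only if it is zero. Since $W^+=0$,
the integral of $p_1$ is a negative multiple of $\int_M|W^-|^2$. Hence
$W^-=0$, and $M$ has constant curvature.

Thus $M=S^4/\Gamma$ for a finite group $\Gamma\subset SO(5)$. It commutes
with the lift of $T$, which is a maximal torus, so it lies in that torus.
As the singular points are isolated, $\Gamma$ acts freely on the equatorial
$S^3$. An abelian group acting freely and linearly on a sphere is cyclic.
\end{proof}

\begin{ex}
Let the group of type $\frac1m(1,1)$, $m\ge3$, act on
$S^4\subset\C^2\oplus\R$. The two poles of the quotient have the chains
$[m]$ and $[2,\dots,2]$, the latter of length $m-1$. So $r=m$, and Theorem
\ref{Mthm2} gives $10-2m+2(m-3)=4$. This is the dimension of the
centralizer $U(2)$.
\end{ex}

\begin{ex}\label{ex:Heis}
Give $\mathbb{CP}^2$ the Fubini--Study metric and the orientation opposite
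to the complex one. Let $\Gamma\cong(\Z/3)^2$ be generated by
$\diag(1,\omega,\omega^2)$, with $\omega=e^{2\pi\sqrt{-1}/3}$, and the
cyclic permutation of the coordinates. Each of its four subgroups of order
three has three fixed points, which form one $\Gamma$-orbit. So
$M=\mathbb{CP}^2/\Gamma$ has four singular points. In our orientation they
have type $\frac13(1,1)=\frac13(1,-2)$, so they are special. We have
$H^1(M^{\sm},\Z/2)=0$ and $r=5$, hence $\dim\Isom(M)=0$. This agrees with
the fact that $\Gamma$ has no invariants in $\mathfrak{su}(3)$. So Theorem
\ref{Mthm} needs some restriction on special points.
\end{ex}

\subsection{Symplectic singularities case}
Let $x\in X$ be a four-dimensional isolated symplectic singularity. By
\cite[Corollary 1.3]{Od}, its germ is that of the vertex of a conical
symplectic variety $C$ with a hyperK\"ahler cone metric. The link $S$ is a
compact $3$-Sasakian $7$-manifold, and the circle in the canonical $\C^*$
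extends to an action of $SU(2)$ (\cite[Theorem 6.16]{NO}). Let $G$ be the
quotient of $SU(2)$ which acts effectively, so that $G=SU(2)$ or $SO(3)$.
Then $M=S/G$ is a positive self-dual Einstein orbifold. Its Killing fields
lift to Killing fields of $S$ which preserve the $3$-Sasakian structure
(see \cite[Chapter 13]{BG}).

\begin{Thm}\label{Mthm3}
Suppose that the canonical $\C^*$-action on $C$ is pseudo-free.
\begin{enumerate}
\item If $S$ is simply connected and at most one pair of orbits is special,
then $C$ has an effective Hamiltonian action of $(\C^*)^2$ commuting with
the canonical action.
\item If $b_2(S)=0$, then $x\in X$ is a quotient singularity.
\end{enumerate}
\end{Thm}

\begin{proof}
The local group of $M$ at the image of $y\in S$ is the stabilizer
$\Gamma\subset G$ of $y$, acting on the normal space $\R^4$ of the orbit.
Every $\gamma\in\Gamma\setminus\{1\}$ is conjugate in $G$ to an element of
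the canonical circle. By hypothesis, its fixed set in $S$ is then a finite
union of circles. The $G$-orbit of $y$ already contains a fixed circle
through $y$. So $\gamma$ has no non-zero fixed vector in $\R^4$, and the
singular points of $M$ are isolated.

Suppose that $\gamma$ has order two. If $G=SU(2)$, then $\gamma=-1$ fixes
the whole three-dimensional orbit of $y$. If $G=SO(3)$, a conjugate of
$\gamma$ acts holomorphically on $C$ and changes the sign of the symplectic
form. Its fixed set in $C\setminus0$ is then Lagrangian, and meets $S$ in
dimension three. Both cases are impossible. Hence $\Gamma$ has odd order,
so it is cyclic.

Over a singular point of $M$ there are exactly two non-free
$\C^*$-orbits, corresponding to the two ends of the axis of $\Gamma$. Their
contact planes are the space $\R^4$ above, with two opposite complex
structures which are compatible with the orientation. So the special pairs
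of orbits correspond to the special points of $M$.

In case (1), $M$ is simply connected as an orbifold, because its orbifold
fundamental group is a quotient of $\pi_1(S)$. By Theorem \ref{Mthm}, it is
toric. So a $2$-torus acts effectively on $C$, preserving the hyperK\"ahler
cone structure. Its complexification acts algebraically, since it preserves
the finite-dimensional graded pieces of the coordinate ring. It preserves
the symplectic form and the Euler vector field, hence also their
contraction, which is a primitive of a multiple of the symplectic form. So
the action is Hamiltonian.

In case (2), the Gysin sequence of $S\to M$ gives $b_2(M)=b_2(S)=0$. By
Theorem \ref{Mthm2}, $M$ is locally isometric to $S^4=\mathbb{HP}^1$. The
metric of $S$ is determined locally by that of $M$, so $S$ is locally
isometric to the unit sphere $S^7$. Therefore $C$ is a finite quotient of
$\C^4$.
\end{proof}

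\end{document}
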